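\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\R{\mathbb{R}}
\def\p{\mathfrak{p}}
\def\ip#1{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[No Oscillation]{No oscillation at collisions in the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a cluster of bodies collides in the Newtonian $n$-body problem, its normalized configuration converges, so there is no infinite spin. We show that this is one case of a general fact: a colliding solution cannot oscillate at all. For all masses, in all dimensions, and for total as well as partial collisions, every subanalytic function of the time, positions and velocities is eventually monotone. Nothing is assumed about the limiting central configuration. The proof combines finite arclength estimates in thin subanalytic tubes with a Hardy field argument for the terms which lie beyond all orders.
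\end{abstract}

\maketitle

\section{Introduction}
Let $n$ point masses $m_i>0$ with positions $q_i\in\R^d$ move according to
$$m_i\ddot q_i=\nabla_iU(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.$$
A solution has a {\em collision} at time $T$ if $q(t)\to q^*$ as $t\nearrow T$ and at least two of the points $q_i^*$ coincide. Bodies with a common limit form a {\em cluster}. There may be several clusters, as well as bodies which do not collide.

It is classical that each cluster shrinks like $(T-t)^{2/3}$ and that its normalized configuration approaches the set of central configurations \cite{Chazy,Sperling}. The infinite spin problem asks whether it converges to a single one. Moeckel and Montgomery \cite{MM} proved this for planar total collisions with an isolated limiting shape. Their method was extended in \cite{GSZ,PZ,YZ}, and Wang and Yu \cite{WY} have now proved convergence for all collisions.

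These theorems say that the normalized configuration travels a finite distance. They still allow it to spiral into its limit. The spin could reverse infinitely often, or three bodies could line up infinitely often before colliding. When the central configuration is nondegenerate, such questions can be studied with convergent series, as Siegel did for triple collision \cite{Siegel}. When it is degenerate no such series are available. Our purpose is to exclude all of this behavior at once.

We call a set or function {\em definable} if it is globally subanalytic \cite{vdDM}. Semialgebraic sets and functions are definable, and so are restrictions of analytic functions to compact boxes.

\begin{definition}
A curve $z(t)$ is {\em non-oscillating} as $t\nearrow T\le\infty$ if, for every definable set $A$, either $z(t)\in A$ for all $t$ near $T$ or $z(t)\notin A$ for all $t$ near $T$.
\end{definition}

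\begin{theorem}\label{th_collision}
If a solution of the $n$-body problem in $\R^d$ has a collision at time $T$, then $(t,q(t),\dot q(t))$ is non-oscillating as $t\nearrow T$. The same is true jointly for any finite number of solutions with collisions at time $T$.
\end{theorem}

The time derivative of a definable function of $(t,q,\dot q)$ is again such a function. So each of them is eventually constant or strictly monotone, and has a finite or infinite limit. In particular:
\begin{itemize}
\item All mutual distances, all their ratios, and all angles between relative positions or velocities are eventually monotone. A planar cluster eventually turns in one direction only, if it turns at all.
\item Three bodies which are not always collinear have only finitely many syzygies near $T$. The same holds for the coplanar instants of four bodies.
\item Every definable vector which does not eventually vanish has a limiting direction, however small it becomes. This applies to the tangent of the normalized configuration curve, to the difference of two colliding solutions, and to the angular momentum of any subsystem in $\R^3$.
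\end{itemize}

Theorem~\ref{th_collision} will be deduced from a result about the blown-up equations.

\begin{theorem}\label{th_secondorder}
Let $W(\mu,x)$ be analytic near the origin of $\R\times\R^D$ and let $\alpha\ne0$, $\omega>0$. Let $x(s)\to0$, $s\to\infty$, be a solution of
\begin{equation}\label{eq_main}
x''-\alpha x'=\nabla_xW(\mu,x),\qquad \mu=e^{-\omega s}.
\end{equation}
If $\alpha<0$, assume that the eigenvalues of $\Hess_xW(0,0)$ exceed $-\alpha^2/4$. Then $(\mu,x,x')$ is non-oscillating.
\end{theorem}

Collisions have $\alpha>0$, where no condition is needed. The case $\alpha<0$ governs completely parabolic motions. For these $q(t)/t^{2/3}$ converges to a central configuration \cite{WY}, and oscillation can really occur.

\begin{theorem}\label{th_parabolic}
Let $x_0$ be a central configuration with $\nabla U(x_0)=-\frac29x_0$, and let $c$ be the least eigenvalue of $\Hess U(x_0)$, both in the mass metric. If $c>-\frac14$, every solution with $q(t)/t^{2/3}\to x_0$ is non-oscillating as $t\to\infty$. If $c<-\frac14$, some such solution oscillates.
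\end{theorem}

The closest earlier work on oscillation concerns analytic gradient flows. Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved that secants of trajectories converge, and Choi and Hung \cite{CH} extended this to evolution equations, including second order ones. The conjecture of Moussu and Kurdyka that gradient trajectories do not oscillate is recorded in \cite{KMP}. The published proofs we know cover special cases \cite{KMP,Sanz,GS}, so Proposition~\ref{prop_gradient} below proves what we need, including that statement.

Gradient flows alone do not settle the collision problem. The restpoint of (\ref{eq_main}) can have nonreal eigenvalues, so the system is not a gradient for any Riemannian metric. Its center manifold carries an approximate gradient flow, as observed in \cite{MM}, but need not be analytic. Moreover, oscillation can be created by terms which no Taylor series detects (see the Appendix).

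The proof therefore has two parts. Sections 2--6 show that an {\em approximate} gradient curve is non-oscillating up to a small error. We enclose the curve in thinner and thinner tubes around definable manifolds of growing dimension, and prove finite arclength across each tube. Sections 7--8 remove the error. There the key fact is that at a collision all nonreal eigenvalues are unstable. We do not bound the number of sign changes uniformly over all solutions.

\section{Blow-up and Center Manifold}
Use the mass inner product on $\R^{nd}$. Write $U=U_0+U_1$, where $U_0$ contains the interactions within clusters. Put
$$s=-\log(T-t),\qquad \mu=(T-t)^{2/3},\qquad q=q^*+\mu x.$$
Newton's equations become (\ref{eq_main}) with $\alpha=\frac13$, $\omega=\frac23$ and
\begin{equation}\label{eq_W}
W(\mu,x)=\tfrac19|x|^2+U_0(x)+\mu\,U_1(q^*+\mu x).
\end{equation}
By \cite{WY}, the normalized configuration of each cluster about its center of mass converges to a central configuration, and the size of the cluster divided by $\mu$ has a positive limit. The centers of mass and the remaining bodies have bounded accelerations. Hence $x(s)$ converges to a point $x_0$, and $W$ is analytic near $(0,x_0)$. After a translation we are in the setting of Theorem~\ref{th_secondorder}.

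\begin{lemma}\label{lem_center}
In Theorem~\ref{th_secondorder}, $x(s)=O(s^{-\theta_0})$ for some $\theta_0>0$. There is an analytic function $f$ near $0$ with $x'=-\nabla f(x)+o(s^{-4})$.
\end{lemma}
\begin{proof}
Since $x$ and $x''-\alpha x'$ are bounded, so are $x'$ and $x''$. Hence $x'\to0$, and $(\mu,x,x')$ converges to a restpoint at the origin. Assume $W(0,0)=0$. Apart from $-\omega$, the eigenvalues solve $\lambda^2-\alpha\lambda=c$, where $c$ is an eigenvalue of $\Hess_xW(0,0)$. So the center space is $\ker\Hess_xW(0,0)$, and the linearization vanishes on it.

For each $N$ there is a $C^N$ center manifold $\{\mu=0,\ x=X(\xi),\ x'=Y(\xi)\}$, and our solution differs by an exponentially small amount from a solution on it \cite{Van}. Here $X$ is an immersion. The flow on the manifold is $\xi'=\phi(\xi)=O(|\xi|^2)$, with $Y=DX\,\phi$.

On the center manifold $|\nabla W|=|DY\phi-\alpha Y|\le C|Y|$. The energy $E=\frac12|x'|^2-W(0,x)$ satisfies $E'=\alpha|Y|^2$. The \L{}ojasiewicz inequality for $E$ gives $|E|^\vartheta\le C|Y|$, with $\frac12<\vartheta<1$ independent of $N$. Integrating as usual gives $|x|\le C|E|^{1-\vartheta}=O(s^{-\theta_0})$ with $\theta_0=(1-\vartheta)/(2\vartheta-1)$.

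The form $\Omega=dY\wedge dX$ satisfies $L_\phi\Omega=\alpha\Omega$. Since $L_\phi$ raises the order of vanishing, $\Omega=O(|\xi|^{N-2})$. Also
$$dE=\alpha\,Y\cdot dX-\iota_\phi\Omega.$$
Replace $X$ and $E$ by their Taylor polynomials in $\xi$ of degree $N$. Let $f=-E/\alpha$ on the resulting analytic submanifold, and extend $f$ to be constant along its normals. Then $Y=-\nabla f(X)+O(|\xi|^{N-1})$. Now take $N$ large.
\end{proof}

Choose $\theta<\theta_0$ with $1/\theta$ a positive integer. The function $s^{-\theta}$ solves the gradient equation $\nu'=-\theta\nu^{1+1/\theta}$. Adding it as a new first coordinate, we obtain a curve satisfying, for large $s$,
\begin{equation}\label{eq_approx}
x(s)=s^{-\theta}\big((1,0,\dots,0)+o(1)\big),\qquad |x'+\nabla f(x)|\le s^{-2}\sigma(s),
\end{equation}
with $\sigma=s^{-2}$. The next four sections prove the following.

\begin{proposition}\label{prop_gradient}
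Let $f$ be analytic near $0$ and let $x$ be a $C^1$ curve satisfying (\ref{eq_approx}), with $\sigma=s^{-2}$ or $\sigma=0$. Then there is a non-oscillating curve $v$ with $|x-v|=O(\sigma)$. If $\sigma=s^{-2}$, one can take $v$ to be $C^1$ and such that every bounded definable function eventually has finite variation along $v$.
\end{proposition}

\section{Definable Functions and Tubes}
We use analytic cell decomposition, definable choice and Whitney stratification \cite{vdDM}. We also use the preparation theorem \cite{Par,LR}. It says that the domain of a definable function $g(u,t)$, $t\in\R$, splits into finitely many cells on each of which
$$g=A(u)\,|t-c(u)|^\lambda\,V(u,t).$$
Here $A$ and $c$ are definable, $\lambda$ is rational, and $V$ lies between two positive constants.

A {\em type} $\p$ on a definable manifold $B$ of dimension $k\ge1$ is an ultrafilter of definable subsets, all of dimension $k$. The germs along $\p$ of definable functions form an ordered field $K$. It contains infinitely large elements, and each bounded element has a real limit. We freely shrink $B$ to a member of $\p$.

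A non-oscillating curve determines such an ultrafilter on any cell of least dimension which eventually contains it. We call this the type of the curve, and the dimension of the cell its {\em dimension}. By cell decomposition, adding a coordinate keeps the curve non-oscillating provided that this coordinate is eventually comparable with each definable function of the curve.

For definable functions $g,h$ of $(u,z)$, $u\in B$, write $g\lesssim h$ or $g=O(h)$ if $|g|\le C|h|$ for all $z$ and all $u$ in some member of $\p$. Write $g\ll h$ or $g=o(h)$ if this holds for every $C>0$. Write $g\asymp h$ if $g\lesssim h\lesssim g$, and $g\sim h$ if $g-h\ll h$. It suffices to check these relations on every definable section $z(u)$. Indeed, one can choose a section on which $|g/h|$ is either infinitely large or at least half its supremum.

Let $\Delta\subset K$ consist of the germs $\dist(\cdot,A)$, where $A$ is nonempty and definable with $\dim A<k$. The next estimate is familiar from the theory of Lipschitz stratifications \cite{Par,HY}.

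\begin{lemma}\label{lem_grad}
For each $g\in K$ there is $\delta\in\Delta$ with $\delta|\nabla g|\lesssim|g|$.
\end{lemma}
\begin{proof}
Cutting $B$ into graphs of bounded slope, we may assume that it is open in $\R^k$. Prepare $g$ and $\partial_ig$ in the variable $u_i$. Let $A$ contain the walls of the cells and the graphs of the functions $c$. On the segment through $u$ in the $i$-th direction, of length $\dist(u,A)$ and centered at $u$, both functions keep their signs and vary by bounded factors. Apply the mean value theorem.
\end{proof}

\begin{lemma}\label{lem_speed}
Let $Z$ be a bounded definable manifold and let $g(u,z)$ be a bounded definable $C^1$ map on an open subset of $B\times Z$. There is a bounded definable map $a(u)$ such that
$$|g_uv|\lesssim(1+|g_z|)\,|Da\,v|\qquad\text{for all }v\in T_uB.$$
\end{lemma}
\begin{proof}
At a point $\gamma$ of the graph of $g$, let $w_\gamma(v)$ be the shortest vector such that $(v,w_\gamma(v))$ is tangent to the graph. It suffices to show that $|w_\gamma(v)|\lesssim|Da\,v|$.

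Take a Whitney stratification of the closure of the graph, compatible with the graph. Shrink $B$ so that every stratum submerses onto it. By Whitney's condition (a) and compactness, the linear maps $w_\gamma$ are bounded as $\gamma$ ranges over a fixed fiber.

So, for fixed $u$, the covectors $\ip{\xi,w_\gamma(\cdot)}$, $|\xi|\le1$, form a bounded set. Choose from it, definably in $u$, a basis of its span with at least half the maximal volume. Every element of the set is a combination of this basis with coefficients at most $2$ in size. The $i$-th basis covector comes from a definable section $(u,\gamma_i(u))$ of the graph, and its value on $v$ is at most $|D\gamma_i\,v|$. Take $a=(\gamma_i)$.
\end{proof}

Now let $M\subset\R^D$ be a definable graph over an open subset of $\R^k$, of codimension $m\ge2$. Let $\p$ be a type on $M$ along which the points tend to $0$ and the slope is $o(1)$. By Lemma~\ref{lem_grad}, moving a point of $M$ by an amount $\ll\Delta$ changes neither its type nor the asymptotic value of any element of $K$. (Here $\ll\Delta$ means $\ll\delta$ for every $\delta\in\Delta$.) Fix a definable orthonormal normal frame $e=(e_1,\dots,e_m)$, and put $\zeta=\sum z_ie_i$. We use two kinds of {\em tubes} $X:B\times Z\to\R^D$, each with a radius $\rho$.

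\smallskip
{\em Shells.} Split the positive elements of $K$ into sets $K_-<K_+$, both closed under multiplication by positive constants, with $\Delta\subset K_+$. The sets $\{\rho_-(p)<r<\rho_+(p)\}$, with $\rho_\pm\in K_\pm$ and $p$ in a member of $\p$, generate a type on $B=M\times(0,\infty)$. If $K_-$ is empty we take $\rho_-=0$. Put
$$u=(p,r),\qquad Z=\{|z|=1\},\qquad X=p+r\zeta,\qquad\rho=r,\qquad Q=1.$$

{\em Balls.} Let $B=M$ and $0<\rho\ll\Delta$, and let $Z$ be a ball of fixed radius in $\R^m$. Put
$$\beta=\nabla\rho,\qquad Q=1+\tfrac14|z|^2|\beta|^2,\qquad X=u+\frac\rho Q\big(\zeta-\tfrac12|z|^2\beta\big).$$
The fibers are pieces of round spheres, bent so as to be nearly orthogonal to the sets $z=\mathrm{const}$. The formula is modeled on Epstein's envelopes of horospheres \cite{Ep}. Note that $\beta\ll1$.

\smallskip
By Lemma~\ref{lem_grad}, the ball map is $C^1$-close to a linear isometry when lengths are measured in units of $\rho$. The same holds for the normal coordinates $p+\sum y_ie_i(p)$ when $|y|$ is a small multiple of a suitable $\delta\in\Delta$. So both kinds of tubes are coordinate systems.

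\begin{lemma}\label{lem_tube}
For either kind of tube, every definable function $g$ on the base satisfies
\begin{equation}\label{eq_H}
\rho|\nabla g|\lesssim|g|,\qquad\text{and}\qquad\rho|\nabla g|\ll1\ \text{ if $g$ is bounded}.
\end{equation}
There is a bounded definable map $a_0(u)$ such that
\begin{equation}\label{eq_metric}
|dX|^2=|du+P\,du|^2+(\rho/Q)^2\,|dz+L\,du|^2,
\end{equation}
where $P$ is symmetric, $|Pv|\lesssim\rho|Da_0v|$ and $|Lv|\lesssim|Da_0v|$.
\end{lemma}
\begin{proof}
For balls, the first estimate is Lemma~\ref{lem_grad}. For shells, a definable set of dimension at most $k$ lies in finitely many graphs $r=g(p)$ and a cylinder over a set of dimension less than $k$. Its distance from $(p,r)$ is $\gtrsim r$, because $|g|\ll r$ or $|g|\gg r$. So Lemma~\ref{lem_grad} applies again. The second estimate follows by subtracting from $g$ its limit.

For shells, (\ref{eq_metric}) is the usual formula in normal coordinates, with $a_0=e$. For balls, write $X=u+\rho w/|w|^2$ with $w=\zeta/|z|^2-\beta/2$. Let $R_w$ be the reflection in $w^\perp$. Since $R_w\,du=du+d\rho\;w/|w|^2$, we find
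$$dX=R_w\Big[du+\frac\rho Q\big(R_\zeta\,d\zeta-\tfrac12|z|^2d\beta\big)\Big].$$
The tangential parts of $de_i$ and $d\beta$ are symmetric operators. Splitting the bracket into tangential and normal parts gives (\ref{eq_metric}) with $a_0=(e,\beta)$.
\end{proof}

\section{Finite Arclength in the Fibers}
Fix a tube of either kind. In this section $\p$ and $K$ refer to its base $B$. Let $b$ be the function $2|\cdot|^{2/\theta}$ of the base point in $M$. Along the curve (\ref{eq_approx}) it is asymptotic to $2s^{-2}$. An {\em approximate trajectory} is a $C^1$ curve in the tube with
$$|x'+\nabla f(x)|<b\rho.$$
Put $b_*=\rho^2b$ and $d\tau=ds/\rho^2$, and let a dot denote $d/d\tau$. Pair the velocity with $dX(0,w)$ and with $dX(v,-Lv)$. By Lemma~\ref{lem_tube} we get
\begin{equation}\label{eq_motion}
\begin{aligned}
\dot z&=-Q^2f_z+O(|\dot a_0|+b_*),\\
\dot u&=-\rho^2f_u+O(\rho|\dot a_0|+\rho b_*)+o(\rho|f_z|).
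\end{aligned}
\end{equation}
Let $\kappa\in K$. On a section $z(u)$, the gradient of $f-\kappa$ is $f_u-\nabla\kappa+(Dz)^Tf_z$. So (\ref{eq_H}) gives
\begin{equation}\label{eq_fu}
\rho\,|f_u-\nabla\kappa|\lesssim|f-\kappa|+|f_z|.
\end{equation}
Define $\delta_\kappa a=-\rho^2\ip{\nabla\kappa,\nabla a}$. Combining (\ref{eq_H}), (\ref{eq_motion}) and (\ref{eq_fu}), first for $a_0$ and then for any bounded $a\in K$, we obtain
\begin{equation}\label{eq_adot}
\dot a=\delta_\kappa a+o\big(|f-\kappa|+|f_z|+|\delta_\kappa a_0|+b_*\big).
\end{equation}
These formulas hold with any definable $C^1$ function on an open part of the tube in place of $f$.

The speeds which ought to be integrable near the level $\kappa$ form the set
$$I_\kappa=\{g\in K:\ |g|\le\delta_\kappa a+Cb_*\text{ for some bounded }a\in K\text{ and some }C\in\R\}.$$
This is a convex real subspace of $K$. It contains $\delta_\kappa a$ for every bounded $a$, because $|\delta_\kappa a|=\delta_\kappa(\pm a)$. If $h\notin I_\kappa$, every element of $I_\kappa$ is $\ll h$. By (\ref{eq_H}), $\delta_\kappa a-\delta_{\kappa'}a\ll\kappa-\kappa'$. Consequently
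\begin{equation}\label{eq_sameI}
\kappa-\kappa'\lesssim h,\quad h\in I_\kappa\qquad\Longrightarrow\qquad I_\kappa=I_{\kappa'}.
\end{equation}

\begin{lemma}\label{lem_barrier}
Let $G$ be a definable $C^1$ function on the tube, $J$ a bounded open interval, and $0<h\notin I_\kappa$. Suppose that on $G^{-1}(J)$
$$|f-\kappa|\lesssim h\lesssim|f_z|,\qquad hG_z-f_z\ll|f_z|.$$
Then $\dot G<0$ on $G^{-1}(J)$ along approximate trajectories.
\end{lemma}
\begin{proof}
By (\ref{eq_adot}), $\dot a\ll|f_z|$ for each bounded $a$. Also $b_*\ll|f_z|$ and $|G_z|\gtrsim1$. So Lemma~\ref{lem_speed} and (\ref{eq_motion}) give $\dot G=-(1+o(1))|f_z|^2/h$.
\end{proof}

The next lemma uses the talweg construction \cite{DK}.

\begin{lemma}\label{lem_levels}
There are $c_0<\dots<c_N$ in $K$ with $c_0\le f\le c_N$ and
$$\dist(f,\{c_j\})\lesssim|f_z|.$$
There is a bounded definable continuous function $\psi(u,c)$, increasing in $c$ and analytic for $c\ne c_j$, with $\psi_c(u,f)\,|f_z|\ge\frac12$ wherever $f\ne c_j$ for all $j$.
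\end{lemma}
\begin{proof}
Let $\ell(u,c)$ be the infimum of $|f_z|$ on the level $f=c$ in the fiber over $u$. It is positive except for finitely many $c$. Choose definably a point $z(u,c)$ of that level with $|f_z|\le2\ell$. Divide the range of $f$ by points $c_j$ so that on each interval $\ell$ is positive and monotone, and the coordinates of $z(u,c)$ are analytic and monotone. Let $\psi(u,c)$ be the sum of the variations of these coordinates within the intervals, up to level $c$. It is bounded and definable.

From $f_z\cdot z_c=1$ we get $\psi_c\ge1/(2\ell)$. If $\ell$ increases on $(c_j,c_{j+1})$, then $c-c_j\le2\ell(c)\big(\psi(c)-\psi(c_j)\big)\lesssim\ell(c)$. If it decreases, use $c_{j+1}$.
\end{proof}

We call the $c_j$ the {\em central levels} and put $h_j=c_{j+1}-c_j$. The Lyapunov function in the next proof plays the role of the control function in \cite{KMP}. Related ideas for moving definable sets appear in \cite{DD}.

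\begin{proposition}\label{prop_fiber}
Given a bounded definable map $a$ on $B$, there are $B_0\in\p$ and $C$ such that every approximate trajectory over $B_0$ with $\int b\,ds\le1$ satisfies
$$\int\big(|\dot z|+|f_z|+|\dot a|\big)\,d\tau\le C.$$
\end{proposition}
\begin{proof}
Include $a$ among the components of $a_0$. If $h_j\notin I_{c_j}$, apply Lemma~\ref{lem_barrier} to $G=(f-c_j)/h_j$ and $J=(\frac13,\frac23)$. It shows that the level $G=\frac12$ is crossed at most once. So the curve splits into at most $N+1$ pieces. On each piece the central level nearest to $f$ belongs to a fixed chain of consecutive levels whose gaps satisfy $h_j\in I_{c_j}$.

Consider one piece. By (\ref{eq_sameI}), all levels of its chain have the same space $I=I_{c_j}$. Let $\kappa$ be one of them. Then $|f-\kappa|\lesssim|f_z|+b_0$, where $b_0\in I$ and $b_0\ge b_*+|\delta_\kappa a_0|$. Thus for every bounded $a$,
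\begin{equation}\label{eq_class}
\dot a=\delta_\kappa a+o(|f_z|+b_0).
\end{equation}

Put $\Phi=\psi(u,f)$, so that $|\Phi_z|=\psi_c|f_z|\ge\frac12$. By Lemma~\ref{lem_speed}, (\ref{eq_motion}) and (\ref{eq_class}), there is $b_1\in I$, $b_1\ge b_0$, with
$$\dot\Phi\le\psi_c|f_z|\,\big(b_1-\tfrac12|f_z|\big).$$
The factor $\psi_c|f_z|$ may be very large, so we flatten $\psi$. Let $\chi(u,\varphi)$ be continuous, vanish at $\varphi=0$, and have
$$\chi_\varphi=\min\big(1,\,1/(b_1\psi_c)\big)\qquad\text{at }\varphi=\psi(u,c).$$
Piecewise, $\chi$ equals $\varphi$ or $c/b_1$ plus a function of $u$. So it is definable and bounded. Put $\Psi=\chi(u,\Phi)$.

The factor $\chi_\varphi\psi_c|f_z|$ is at least $\frac12$ where $|f_z|\ge4b_1$, and at most $4$ elsewhere. Hence $\chi_\varphi\dot\Phi\le5b_1-\frac18|f_z|$. Applying Lemma~\ref{lem_speed} and (\ref{eq_class}) to $\chi_u\dot u$, we get
$$\dot\Psi\le-\tfrac1{10}|f_z|+b_2,\qquad b_1\le b_2\in I.$$
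Choose a bounded $a_1$ with $3b_2\le\delta_\kappa a_1+Cb_*$. By (\ref{eq_class}),
\begin{equation}\label{eq_lyap}
\frac d{d\tau}(\Psi-a_1)\le-\tfrac1{20}|f_z|-b_2+Cb_*.
\end{equation}
Now $\Psi-a_1$ is bounded and $\int b_*\,d\tau\le1$, so $\int(|f_z|+b_2)\,d\tau$ is bounded. This controls $\dot a_0$ and $\dot z$ as well.

The computation is valid off finitely many levels $f=c(u)$, across which $\Psi$ is continuous. Being an approximate trajectory is a $C^1$-open condition on compact segments. So we may assume that the curve is analytic and meets these levels only finitely often. The exception is when $f$ is constant on the fibers, and then (\ref{eq_lyap}) holds with $\Psi=0$.
\end{proof}

\section{Motion in the Radial Direction}
Proposition~\ref{prop_fiber} controls a curve which stays in a single ball or shell. We must also exclude a curve whose distance from $M$ swings back and forth through many orders of magnitude.

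Let $x(s)$ satisfy (\ref{eq_approx}). Let $r(s)$ be its distance from $M$, and $p(s)$ the foot of the normal. Suppose that $p(s)$ has type $\p$ and that $r\ll\Delta$. Here $\p$ and $K$ again refer to $M$, and we identify $\sigma$ with the element $|p|^{2/\theta}$ or $0$ of $K$. Put
\begin{equation}\label{eq_cut}
K_-=\{\rho>0:\limsup r/\rho=\infty\},\qquad K_+=\{\rho>0:\ r/\rho\to0\}.
\end{equation}

\begin{proposition}\label{prop_radial}
Suppose that every positive element of $K$ lies in $K_-\cup K_+$, and that $K_-$ has an element $\ge\sigma$. Then $r/\rho\to\infty$ for every $\rho\in K_-$.
\end{proposition}
\begin{proof}
{\em Step 1: the shell.} Use the shell defined by $K_\pm$, with $\rho_-\ge\sigma$. The late segments of $x$ which lie in it are approximate trajectories. Let $\eta$ be the norm of the fiber gradient of $f$ in the shell. Let $c_j(p,r)$ be its central levels and $h_j$ their gaps. After shrinking the shell there are constants $C_0,C_1,C_2\ge1$ with these properties.
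\begin{enumerate}
\item[(i)] $\int\eta\,r^{-2}ds\le C_0$ along each late segment in the shell.
\item[(ii)] $r|\nabla h_j|\le C_1h_j$.
\item[(iii)] The Euclidean gradient satisfies $r|\nabla(f-c_j)|\le C_2\eta$ wherever $|f-c_j|\le2\dist(f,\{c_i\})$.
\item[(iv)] For each $j$, either $(f-c_j)/h_j$ has negative derivative along $x$ whenever it lies in $(\frac13,\frac23)$, or there is a bounded $a_j(p,r)$ with
$$h_j\le-r^2\ip{\nabla c_j,\nabla a_j}+O(r^2b),\qquad r|\nabla a_j|\le1/(10C_1).$$
\end{enumerate}
These follow, in order, from Proposition~\ref{prop_fiber}, from (\ref{eq_H}), from (\ref{eq_fu}) with Lemma~\ref{lem_levels}, and from Lemma~\ref{lem_barrier} with (\ref{eq_H}). Put $R=\exp(4C_0C_2+3)$.

\smallskip
{\em Step 2: the ball.} Take any $\rho\in K_-$ with $\rho\ge4\rho_-$, and define
$$\lambda_j(p,r)=-r\,\partial_rc_j+r^2\ip{\nabla\log\rho,\nabla_pc_j}.$$
This measures the growth of $r/\rho$ under the flow of $-\nabla c_j$. It does not change if $\rho$ is multiplied by a constant. By the preparation theorem in the variable $r$, we can choose that constant so large that each $\lambda_j$ and $h_j$ keeps its sign and order of magnitude for $\frac13\le r/\rho\le R+1$. Let $\lambda_j^0,h_j^0\in K$ be their values at $r=\rho$. Since $\rho|\nabla\log\rho|\ll1$, (ii) gives in this range
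\begin{equation}\label{eq_lambdadiff}
|\lambda_{j+1}-\lambda_j|\le2C_1h_j.
\end{equation}

From now on use the ball coordinates $(u,z)$, $|z|<R+1$, for the radius $\rho$, and the corresponding time $\tau$. Regard $c_j$ as a function on the annulus $\frac12\le|z|\le R$. Let $\kappa_j\in K$ be its value at a fixed unit vector $z_0$. Put $I_j=I_{\kappa_j}$, and write $i_j$ for unspecified nonnegative elements of $I_j$. We claim that on the annulus
\begin{equation}\label{eq_key}
(c_j)_z=-\lambda_j\frac z{|z|^2}+o(\lambda_j^0)+O(i_j),\qquad |c_j-\kappa_j|\lesssim|\lambda_j^0|+i_j.
\end{equation}

To prove this, follow the flow of $-\nabla c_j$. Let $Y$ be the vector of normal coordinates divided by $\rho(p)$. In the shell $c_j$ has zero fiber gradient, so (\ref{eq_motion}) gives
$$\dot Y=(1+o(1))\,\lambda_j\,Y/|Y|^2+O(|\dot e|+b_*),\qquad e=e(p).$$
As functions of $(u,z)$, both $Y$ and $e(p)$ are bounded. Moreover $Y-z$, $Y_z-\mathrm{Id}$ and $e_z$ are $o(1)$. By Lemma~\ref{lem_speed} there is a bounded map $a(u)$, which we take to include $a_0$, such that
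$$\dot Y-\dot z\quad\text{and}\quad\dot e\quad\text{are}\quad o(|\dot z|)+O(|\dot a|).$$
In the ball, (\ref{eq_motion}) and (\ref{eq_adot}) for the function $c_j$ give
$$\dot z=-Q^2(c_j)_z+O(|\dot a|+b_*),\qquad|\dot a|\le i_j+o\big(|c_j-\kappa_j|+|(c_j)_z|\big).$$
Together these prove the first formula in (\ref{eq_key}), up to an extra error $o(|c_j-\kappa_j|+|(c_j)_z|)$. The annulus is connected, so $\sup|c_j-\kappa_j|\lesssim\sup|(c_j)_z|$. Taking suprema absorbs the extra error and proves the claim.

Suppose now that the second alternative of (iv) holds for $j$. Along the same flow, at $|z|=1$, we compute $\dot a_j$ in two ways. In the shell,
$$\dot a_j=-\rho^2\ip{\nabla c_j,\nabla a_j}+O(|\dot e|+b_*).$$
In the ball, $\dot a_j=(a_j)_z\dot z+(a_j)_u\dot u$. Here $|(a_j)_z|\le(1+o(1))/(10C_1)$, and the last term is controlled by Lemma~\ref{lem_speed} and (\ref{eq_adot}). Using (\ref{eq_key}), we obtain
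\begin{equation}\label{eq_smallgap}
h_j\le|\lambda_j|/(5C_1)+i_j\qquad\text{on }|z|=1.
\end{equation}

\smallskip
{\em Step 3: closing the barriers.} Let $\epsilon_j=0$ if $\lambda_j^0\in I_j$, and otherwise let $\epsilon_j$ be the sign of $\lambda_j^0$. If $h_j^0\in I_j$, then (\ref{eq_sameI}) and (\ref{eq_lambdadiff}) give $I_j=I_{j+1}$ and $\epsilon_j=\epsilon_{j+1}$. Call the $j$-th gap {\em separating} unless $h_j^0\in I_j$ or $\epsilon_j=\epsilon_{j+1}\ne0$.

Consider a separating gap, and put $h=\kappa_{j+1}-\kappa_j\asymp h_j^0$. Then $h$ lies in neither $I_j$ nor $I_{j+1}$. Either $\lambda_j$ and $\lambda_{j+1}$ have opposite signs, or one of them is $\ll h$. So by (\ref{eq_lambdadiff}) both are at most $3C_1h_j$ in size. This contradicts (\ref{eq_smallgap}), so the first alternative of (iv) holds.

It also follows from (\ref{eq_key}) that the gradients of $c_j$ and $c_{j+1}$ along the sphere $|z|=1$ are $\ll h$. Inside that sphere replace $c_i$, for $i=j,j+1$, by
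$$\tilde c_i=\kappa_i+|z|^2\big(c_i(u,z/|z|)-\kappa_i\big).$$
Both $\tilde c_i-\kappa_i$ and its $z$-gradient are $\ll h$. Define
$$G=\frac{f-c_j}{c_{j+1}-c_j}\ \text{ outside the sphere},\qquad G=\frac{f-\tilde c_j}{\tilde c_{j+1}-\tilde c_j}\ \text{ inside}.$$
This function is continuous on the whole region $r<\rho_+$, which contains $x(s)$ for large $s$.

The ball has its own central levels $c'_l$. Choose an open interval $J\subset(\frac13,\frac23)$ whose closure avoids the limits of the quotients $(c'_l-\kappa_j)/h$. By Lemma~\ref{lem_levels}, $|f_z|\gtrsim h$ where the inner formula takes values in $J$. So Lemma~\ref{lem_barrier} applies to the inner formula. Thus both formulas for $G$ have negative derivative along $x$ when $G\in J$. A fixed value in $J$ is therefore crossed at most once for large $s$.

\smallskip
{\em Step 4: crossing the annulus.} For large $s$, the curve stays on one side of each barrier from Step 3. So there is a fixed block of consecutive indices, containing no separating gap, with the following property. Whenever $1\le|z|\le R$, the hypothesis of (iii) holds for some $j$ in the block. All $\epsilon_j$ in the block have a common value $\epsilon$.

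For such $j$ we have $|f_z-(c_j)_z|\le(1+o(1))C_2\eta/|z|$. By (\ref{eq_key}), formula (\ref{eq_adot}) becomes $\dot a=\delta_{\kappa_j}a+o(\eta+|\lambda_j^0|+i_j)$. Hence (\ref{eq_motion}) gives
$$\Big|\frac d{d\tau}\log|z|-\frac{\lambda_j}{|z|^2}\Big|\le\frac{2C_2\eta}{|z|^2}+o(\lambda_j^0)+i_j.$$
By (i), $\int\eta|z|^{-2}d\tau\le2C_0$ on each late segment in $1\le|z|\le R$.

If $\epsilon=1$, then $\log|z|$ decreases by at most $4C_0C_2<\log R$ on such a segment. If $\epsilon=-1$, it increases by at most that much.

If $\epsilon=0$, the whole block has one space $I$, and
$$\Big|\frac d{d\tau}\log|z|\Big|\le2C_2\eta|z|^{-2}+b_1,\qquad b_1\in I.$$
By the definition of $I$ and the formula for $\dot a$, there is a bounded $a\in K$ with $\dot a\ge b_1-Cb_*-\eta/(C_0|z|^2)$. Since $a$ has a limit along $\p$ and $b$ is integrable in $s$, we get $\int b_1\,d\tau\le2+o(1)$. Again the change in $\log|z|$ is less than $\log R$.

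In every case, one of the two directions of crossing $1\le|z|\le R$ is eventually impossible. Since $\limsup r/\rho=\infty$, it follows that $r\ge\rho/2$ for large $s$. We can take $\rho$ larger than any multiple of a given element of $K_-$, so the proposition follows.
\end{proof}

\section{Approximate Gradient Curves}
We now prove Proposition~\ref{prop_gradient}. Add two coordinates which vanish along $x$ and on which $f$ does not depend.

Call a non-oscillating curve $v$ of dimension $k\ge1$ {\em good} if $|x-v|\ll\dist(v,A)$ for all nonempty definable $A$ with $\dim A<k$. The curve $(s^{-\theta},0,\dots,0)$ is good. The two added coordinates ensure that every good curve has codimension at least $2$.

Choose a good $v$ with $k$ maximal. After a rotation of coordinates, $v$ lies on a graph $y=\gamma(u)$, $u\in\R^k$, of slope $o(1)$. Write $x=(u,y)$. Then $u(s)$ has the same type as the projection of $v$. We regard $K$ as the field of germs of definable functions of $u$.

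Call a definable graph $M$ {\em admissible} if it differs from $\gamma$ by an amount $\ll\Delta$. Its slope is $o(1)$ by Lemma~\ref{lem_grad}, and $r=\dist(x,M)\ll\Delta$. We will show that some admissible $M$ has $r=O(\sigma)$. Suppose that none does. We use the maximality of $k$ in the following form. The notation $o(S)$ means $o(\rho)$ for every $\rho\in S$.

\begin{lemma}\label{lem_raise}
Let $w$ be a non-oscillating curve, and $S$ a set of positive definable functions of $w$, one of which is $\ll\Delta$. Suppose that some definable function $v$ of $w$ satisfies $|x-v|=o(S)$. Then $\dist(x,M)=o(S)$ for some admissible $M$.
\end{lemma}
\begin{proof}
Choose such a $v$ of least dimension. If $A$ has smaller dimension, then $\dist(v,A)$ is not $o(S)$, for otherwise a nearest point of $\bar A$ would be a better choice. Since $\dist(v,A)$ is a definable function of $w$, it is $\gtrsim\rho$ for some $\rho\in S$.

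The first $k$ coordinates of $v$ have the same type as $u$, so its dimension is at least $k$. Thus $v$ is good, and its dimension is exactly $k$. Therefore $v$ lies on a definable graph over $u$, and this graph is admissible.
\end{proof}

{\em Case 1: for every admissible $M$ there is $\rho\in K$ with $0<\limsup r/\rho<\infty$.} Then $\sigma\ll\rho\ll\Delta$. So $x$ is eventually an approximate trajectory in a ball of radius $\rho$. By Proposition~\ref{prop_fiber}, $z$ converges to some $z_\infty\ne0$. Displacing $M$ by $\rho z_\infty$ gives an admissible graph at distance $o(\rho)$ from $x$. Let $S$ be the set of all $\rho$ which arise in this way. No admissible graph is at distance $o(S)$.

Start with $w=u$ and consider the coordinates $y_i$ in turn. If $y_i-g=o(S)$ for some definable function $g$ of $w$, put $v_i=g$. Otherwise, given any such $g$, choose $\rho\in S$ with $y_i-g\ne o(\rho)$, and an admissible $\gamma$ with $y-\gamma=o(\rho)$. Then $|\gamma_i-g|\gtrsim\rho$, so $y_i-g$ eventually has the sign of $\gamma_i-g$. Thus $(w,y_i)$ is non-oscillating. In that case we add $y_i$ to $w$ and put $v_i=y_i$. At the end we have $|x-(u,v)|=o(S)$, contrary to Lemma~\ref{lem_raise}.

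\smallskip
{\em Case 2: for some admissible $M$, the sets (\ref{eq_cut}) contain all positive elements of $K$.} We claim that $(p(s),r(s))$ is non-oscillating and has the type of the shell. If $\sigma\ne0$ then $\sigma\in K_-$. So whenever $K_-$ is nonempty, the claim follows from Proposition~\ref{prop_radial}.

If $K_-$ is empty, then $\sigma=0$ and we only need $r>0$ for large $s$. If $\nabla f$ is tangent to $M$, then $M$ is invariant, and a late zero of $r$ would force $r\equiv0$. Otherwise some normal coordinate has a derivative of fixed sign in a neighborhood $r<\rho$, $\rho\in K$. This neighborhood eventually contains the curve, so that coordinate vanishes at most once. The claim is proved.

By Proposition~\ref{prop_fiber} for the shell, $z$ converges to a unit vector $z_\infty$. So $v=p+r\sum(z_\infty)_ie_i(p)$ satisfies $|x-v|=o(r)$. Lemma~\ref{lem_raise}, with $w=(p,r)$ and $S=\{r\}$, gives an admissible graph at distance $o(r)$. Then $r$ is asymptotic to the distance between the two graphs, which is an element of $K$. This contradicts the assumption of Case 2.

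\smallskip
We have found a non-oscillating $v$ with $|x-v|=O(\sigma)$. Suppose $\sigma=s^{-2}$. Among the definable functions of $v$ with this property choose one of least dimension. For its type, $\sigma\ll\Delta$. So $x$ is an approximate trajectory in a ball of radius $\sigma$ around a graph containing it. The base point $u(s)$ in this ball is a $C^1$ non-oscillating curve within $O(\sigma)$ of $x$. By Proposition~\ref{prop_fiber}, each bounded definable function has finite variation along it. This proves Proposition~\ref{prop_gradient}.

\section{Terms Beyond All Orders}
We begin with a version of Levinson's method \cite{Lev}. Consider
\begin{equation}\label{eq_split}
\eta_1'=\Lambda(s)\eta_1+N_1(s,\eta),\qquad\eta_2'=A(s)\eta_2+N_2(s,\eta),
\end{equation}
where $\Lambda=\diag(\lambda_i)$ is real and $\ip{A\xi,\xi}\ge c|\xi|^2$ with $c>0$. Put $E_i=\exp\int\lambda_i$. A {\em weight} is a positive $C^1$ function $\rho$ such that each $E_i/\rho$ is eventually monotone. If the block $\eta_2$ is present, we also require $\rho'/\rho\le c/2$ for large $s$.

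\begin{lemma}\label{lem_fixed}
Let $\rho$ be a weight. On $|\eta|\le\rho(s)$, let $N_1$ be Lipschitz with an integrable constant. Let $N_2$ be Lipschitz with constant $C$ in $\eta_1$ and $c/4$ in $\eta_2$. Suppose that $N_1(s,0)/\rho$ is integrable and $N_2(s,0)=o(\rho)$.
\begin{enumerate}
\item[(a)] There is a solution with $\eta=o(\rho)$.
\item[(b)] Let $\rho_1\le\rho$ be a weight such that $N_1(s,0)/\rho_1$ is integrable and $N_2(s,0)=O(\rho_1)$. Suppose that each $E_i$ which is $o(\rho)$ is $O(\rho_1)$. Then every solution which is $o(\rho)$ is $O(\rho_1)$.
\item[(c)] If $N(s,0)=0$ and no $E_i$ is $o(\rho)$, then every solution which is $o(\rho)$ eventually vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
Use variation of constants on $[s_0,\infty)$. If $E_i=o(\rho)$, integrate the $i$-th equation from $s_0$ with a prescribed initial value. Integrate all the other equations from $\infty$. The solutions which are $o(\rho)$ are the fixed points of these operators among functions which are $o(\rho)$.

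For large $s_0$, after division by $\rho$, the kernels for $\eta_1$ are bounded by $2$. The kernel for $\eta_2$ has integral at most $2/c$. So the operators are contractions in the norm
$$\sup\big(|\eta_1|+\varepsilon|\eta_2|\big)/\rho,\qquad\varepsilon=c/(8C),$$
and they preserve the condition $\eta=o(\rho)$. This gives (a) and (c). In case (b) the same kernel bounds hold for $\rho_1$. The iterates of $0$ converge to the given solution and stay bounded in the $\rho_1$-norm.
\end{proof}

By a {\em Hardy field} we mean a set $H$ of $C^1$ germs at $s=\infty$ which is closed under differentiation and under definable functions, and whose finite tuples are non-oscillating. A non-oscillating solution of a definable differential equation generates one. By Zorn's lemma each is contained in a maximal one. The elements of $H$ are eventually monotone, so the bounded ones have integrable derivatives.

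A maximal $H$ contains every solution of $y'=\lambda y+g$ with $\lambda,g\in H$. Indeed, for $h\in H$ the function $(y-h)\exp(-\int\lambda)$ is eventually monotone. So $y$ is comparable with every element of $H$ and can be adjoined. In particular $H$ contains $s$, and the integrals and exponentials of its elements. See \cite{Ros} for this argument, and \cite{ADH} for the adjunction of limits of successive approximations, which inspired the next proof.

A set or function is {\em $H$-definable} if it comes from a definable family by substituting elements of $H$ for the parameters.

\begin{proposition}\label{prop_hardy}
Let $H$ be maximal. Let $\Lambda$ and $A$ be as above, with bounded entries in $H$ and $\lim\lambda_i\le0$. Let $F(s,y)$ be $H$-definable, bounded and $C^1$ on $|y|<\rho_0(s)$, with $|D_yF|\le e(s)$. Here $\rho_0,e\in H$, $\rho_0$ is bounded and $e$ is integrable. Then every solution of
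$$y'=(\Lambda\oplus A)y+F(s,y),\qquad y=o(\rho_0),$$
has its components in $H$.
\end{proposition}
\begin{proof}
Suppose that $y\notin H^D$.

\smallskip
{\em Step 1: every approximation can be improved.} Let $\gamma\in H^D$ with $\gamma=o(\rho_0)$, and put $\eta=y-\gamma$. We claim that $\eta/\rho$ has a nonzero limit for some $\rho\in H$. We have
$$\eta'=(\Lambda\oplus A)\eta+g+\mathcal E(s)\eta,\qquad g\in H^D\text{ bounded},\quad|\mathcal E|\le e.$$
Choose a solution $p$ of $p'=(\Lambda\oplus A)p+g$ as follows. In the diagonal block take $p_i\in H$, adjusted so that $p_i/E_i$ tends to $0$ or $\pm\infty$. These grow at most subexponentially.

In the second block take the bounded solution. It is zero or asymptotic to a vector over $H$. To see this, let $\bar g\ne0$ be the second block of $g$. Let $\ell\in[-\infty,0]$ be the limit of $|\bar g|'/|\bar g|$, and let $A_0=\lim A$. By variation of constants, the solution is asymptotic to $(\ell-A_0)^{-1}\bar g$ if $\ell$ is finite, and to $-\int_s^\infty\bar g$ otherwise.

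Suppose that $\rho\in H$ is a weight with $|p|\lesssim\rho$ and $\eta=O(\rho)$. Then $\eta-p$ solves the unperturbed homogeneous equation up to an integrable multiple of $\rho$. So $(\eta-p)/\rho$ converges, and its limit is supported on the indices with $E_i\asymp\rho$. Also $p/\rho$ converges, and its limit vanishes on those indices. Thus either the claim holds for $\rho$, or both $\eta$ and $p$ are $o(\rho)$.

Now list, by decreasing order of magnitude and without repetitions, the following weights: $e^{cs/4}$, the $E_i$ which are $\gtrsim|p|$, and an element of $H$ asymptotic to $|p|$ if $p\ne0$. Certainly $\eta$ is bounded by the first. If $\eta$ and $p$ are $o(\rho)$ for one weight $\rho$ in the list, Lemma~\ref{lem_fixed}(b) applied to $\eta-p$ bounds $\eta$ by the next. If there is no next weight, then $p=0$, and Lemma~\ref{lem_fixed}(c) gives $\eta=0$, which is excluded. This proves the claim.

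\smallskip
{\em Step 2: an approximating graph.} Let $S$ be the set of positive $\rho\in H$ such that $y-\gamma=o(\rho)$ for some $\gamma\in H^D$. By Step 1, $S$ has no least order of magnitude, and no $\gamma\in H^D$ has $y-\gamma=o(S)$. For an $H$-definable set $M$, the distances $\dist(\gamma,M)$ belong to $H$. Hence $\dist(y,M)$ is either $o(S)$ or $\gtrsim\delta$ for some $\delta\in S$. Choose $M$ of least dimension $k$ with $\dist(y,M)=o(S)$. Then $k\ge1$.

For a fixed $k$-plane $T$, choose linear coordinates $Y=(Y_1,Y_2)$ on it as follows. Let $Y_2$ be the orthogonal projection of $y_2$ onto $T\cap\{y_1=0\}$. Let $Y_1$ consist of coordinates of $y_1$ which form a coordinate system on the projection of $T$ to the first block. On $T$ the remaining coordinates of $y$ depend only on $Y_1$. On nearby planes they have bounded slope in $Y_1$ and arbitrarily small slope in $Y_2$.

By compactness of the Grassmannian and cell decomposition, we may therefore assume that $M$ is a graph $y=\Gamma(s,Y)$ with these slope bounds. Let $Y(s)$ denote the coordinates of $y(s)$. By the minimality of $k$, the frontier of $M$ is at distance $\gtrsim\delta$ from $y$ for some $\delta\in S$. So, after decreasing $\delta$, the map $\Gamma$ is defined on the ball of radius $\delta$ about $Y(s)$. Moreover $y-\Gamma(s,Y)=o(S)$.

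For the same reason, $Y(s)$ stays at a distance belonging to $S$ from the boundary of any $H$-definable set in $Y$-space. It can be approximated more closely than this by a point of $H^k$. It follows that every curve $\tilde Y=Y+o(S)$ is non-oscillating jointly with any tuple from $H$, and that $\tilde Y\notin H^k$.

\smallskip
{\em Step 3: an exact solution on the graph.} Evaluate the vector field at $\Gamma(s,\tilde Y)$ and keep its $Y$-components. This gives an $H$-definable differential equation for $\tilde Y$. In terms of $\eta=\tilde Y-Y(s)$, it has the form (\ref{eq_split}).

The diagonal block consists of the selected $\lambda_i$, and $N_1$ has Lipschitz constant $O(e)$. The second block is the orthogonal compression of $A$, which satisfies the same lower bound. By the slope bounds, $N_2$ has the Lipschitz constants required in Lemma~\ref{lem_fixed}. Finally, $N_1(s,0)=e\cdot o(S)$ and $N_2(s,0)=o(S)$.

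Choose $\rho\in S$ with $\rho\ll\delta$, so small that each $E_i$ which is $o(\rho)$ is $o(S)$. Lemma~\ref{lem_fixed}(a) gives a solution $\eta=o(\rho)$. By (b) it is $O(\rho_1)$ for every $\rho_1\in S$, and hence it is $o(S)$. By Step 2 and the differential equation, $H$ and $\tilde Y$ generate a Hardy field larger than $H$. This contradicts maximality.
\end{proof}

\section{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{th_secondorder}]
Take $f$ and the extended curve $x$ as in (\ref{eq_approx}), and let $v$ be given by Proposition~\ref{prop_gradient}. Diagonalize $-\Hess f(v)=\mathcal O\Lambda\mathcal O^T$ with $\mathcal O$ orthogonal and definable in $v$. Then $\mathcal O'$ is integrable.

We look for an exact gradient trajectory $\tilde x=x+\mathcal O\eta$. The equation for $\eta$ is $\eta'=\Lambda\eta+N_1(s,\eta)$. Here $N_1(s,0)=O(s^{-4})$, and $N_1$ has Lipschitz constant $O(|\mathcal O'|+s^{-2})$ on $|\eta|\le s^{-2}$. We have $1/s=v_1^{1/\theta}+O(s^{-2})$. So, after moving an integrable diagonal term into $N_1$, each $\lambda_i+2/s$ has constant sign. Thus $s^{-2}$ is a weight, and Lemma~\ref{lem_fixed}(a) gives $\tilde x=x+o(s^{-2})$.

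By Proposition~\ref{prop_gradient} with $\sigma=0$, the curve $\tilde x$ is non-oscillating. It lies in a maximal Hardy field $H$, which also contains $\mu$. Dropping the extra coordinate, we have $\gamma\in H^D$ with
$$Z=(x-\gamma,\ x'-\gamma')=O(s^{-2}).$$

On the ball $|Z|\lesssim s^{-3/2}$, equation (\ref{eq_main}) takes the form
$$Z'=\begin{bmatrix}0&I\\ \Hess_xW(0,\gamma)&\alpha I\end{bmatrix}Z+F(s,Z).$$
Here $F$ is $H$-definable and bounded, with an integrable Lipschitz constant. Diagonalize the symmetric matrix $\Hess_xW(0,\gamma)$ by an orthogonal matrix over $H$. The linear part splits into $2\times2$ blocks with eigenvalues $\frac12\big(\alpha\pm\sqrt{\alpha^2+4c_i}\big)$, where $c_i\in H$.

If $\lim c_i>-\alpha^2/4$, the limiting eigenvalues are real and distinct. We diagonalize the block by a matrix over $H$ which is bounded together with its inverse. Otherwise $\alpha>0$ by hypothesis, and both limiting eigenvalues have real part $\alpha/2>0$. Then a constant change of basis makes the symmetric part of the block positive definite for large $s$.

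These changes of variables are bounded and lie in $H$, so they add only integrable terms to $D_ZF$. Collect the diagonal entries with limit $\le0$ into $\Lambda$, and everything else into $A$. Proposition~\ref{prop_hardy} shows that $Z$ has its components in $H$. Hence so does $(\mu,x,x')$, which is therefore non-oscillating.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_collision}]
Apply Theorem~\ref{th_secondorder} to (\ref{eq_W}). The quantities
$$t=T-\mu^{3/2},\qquad q=q^*+\mu x,\qquad\dot q=\mu^{-1/2}\big(x'-\tfrac23x\big)$$
are semialgebraic functions of $(\mu,x,x')$. For several solutions, use the sum of their functions $W$ on the product space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_parabolic}]
With $s=\log t$ and $q=t^{2/3}x$, Newton's equations become (\ref{eq_main}) with $\alpha=-\frac13$ and $W=\frac19|x|^2+U(x)$. The condition $c>-\frac14$ says that $\Hess W(x_0)>-\frac1{36}=-\alpha^2/4$. So Theorem~\ref{th_secondorder} gives the first statement.

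If $c<-\frac14$, let $\xi$ be an eigenvector for $c$. The linearized equation has a solution $e^{-s/6}\cos(\omega_0s)\,\xi$ with $\omega_0>0$, on which the nonlinear terms are $O(e^{-s/3})$. Choose $\varepsilon\in(\frac16,\frac13)$ so that $-\varepsilon$ is not the real part of an eigenvalue. The contraction principle in the space of functions which are $O(e^{-\varepsilon s})$ gives a solution
$$x=x_0+e^{-s/6}\cos(\omega_0s)\,\xi+O(e^{-\varepsilon s}).$$
The vector $x_0$ is an eigenvector of $\Hess U(x_0)$ with eigenvalue $\frac49$, so $\ip{x_0,\xi}=0$. Hence $\ip{q(t),\xi}$ changes sign infinitely often.
\end{proof}

\section{Appendix}
Two examples show why finite arclength and a gradient flow on the center manifold are not enough to rule out oscillation.

First, let $u\in\R$ and $\zeta\in\mathbb C$ satisfy
$$u'=-u^2,\qquad\zeta'=(-1+iu)\zeta.$$
This system is analytic, and its eigenvalues at the origin are real. The flow on the center manifold $\zeta=0$ is a gradient flow. The solution $u=1/s$, $\zeta=e^{-s+i\log s}$ has finite arclength, yet it spins around the center manifold infinitely often. In our proof this behavior is excluded by the symmetry of $\Hess_xW$ along the whole orbit. The eigenvalues at the restpoint do not exclude it.

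Second, for $u>0$ consider
$$u'=-u^2,\qquad y'=-y+e^{-1/u}\cos(1/u).$$
This vector field extends smoothly to the origin, where it has the same Taylor series as a polynomial gradient. It has the oscillating solution $u=1/s$, $y=e^{-s}\sin s$. So no argument which uses only the smoothness and the Taylor series of the reduced equations can prove Theorem~\ref{th_collision}. This is why Section 7 returns from the center manifold to the original analytic equations.

\end{document}
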